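# Sharp partial regularity for the complex Monge–Ampère equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous plurisubharmonic solution of $\det(u_{j\bar k})=f$, with $f$ positive and Hölder continuous, is classical outside a closed set of Lebesgue measure zero. This is optimal for every Hausdorff gauge. In particular, a continuous solution of $\det(u_{j\bar k})=1$ in a domain of $\mathbb C^n$ can have a singular set of Hausdorff dimension $2n$, so the complex analogue of Mooney's codimension-one theorem is false. In contrast, we show that Mooney's theorem holds for all admissible solutions of the real equations $\sigma_k(D^2u)=1$.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be open, $n\ge2$. We study plurisubharmonic (psh) solutions, in the sense of Bedford and Taylor, of
$$\det(u_{j\bar k})=f>0\quad\text{in }\Omega. \tag{1}$$
The *singular set* $\Sigma(u)$ consists of the points having no neighbourhood on which $u$ is $C^2$. It is relatively closed. The partial regularity problem asks how large it can be.

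### Previous results

For the real equation $\det D^2u=1$ in $\mathbb R^d$, Mooney [20] proved that $\mathcal H^{d-1}(\Sigma(u))=0$ and that the exponent is optimal for $d\ge3$. For admissible solutions of the real $k$-Hessian equations, the singular set is known to be Lebesgue null; see Shankar–Yuan [23], Lian–Zhang [19, Corollary 4.2] for $k>d/2$, and Fan [15]. X. Hu [18] improved this to $\mathcal H^{d-1}(\Sigma(u))=0$ for *convex* solutions of $\sigma_k(D^2u)=1$.

These results rest on convexity or on interior Hölder or gradient estimates, which are not available for (1). Singular solutions of (1) were found by Błocki [3] and He [16]. J. Wang and W. Wang [25] constructed, with $f=1$:

- a bounded solution that is discontinuous almost everywhere and nowhere differentiable;
- a continuous solution with zero boundary values on a hyperconvex domain that is neither Dini continuous nor in $W^{2,1}_{\rm loc}$.

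The local regularity theorems for (1) require additional hypotheses. Examples are $u\in W^{2,p}$ with $p>n(n-1)$ (Błocki–Dinew [4]), $u\in C^{1,\beta}$ with $\beta>1-2/n$ (Deng et al. [13]), and a quadratic lower bound (J. Hu–Sheng [17]).

To my knowledge, no bound on $\Sigma(u)$ was known for general continuous solutions, even for $n=2$ and $f=1$. Nor do I know an earlier continuous example with $\dim\Sigma(u)>2n-1$. For $n\ge3$ the value $2n-1$ is approached by Mooney's examples, regarded as functions of $\operatorname{Re}z$.

### New results

**Theorem 1.** *Let $u$ be a continuous psh solution of (1), where $0<f\in C^\alpha_{\rm loc}(\Omega)$ and $0<\alpha<1$. Then $\Sigma(u)$ has Lebesgue measure zero, and $u\in C^{2,\alpha}_{\rm loc}(\Omega\setminus\Sigma(u))$. If $f$ is smooth, then $u$ is smooth off $\Sigma(u)$.*

By the first Wang–Wang example, "continuous" cannot be replaced by "bounded". The next theorem shows that the bound on $\Sigma(u)$ cannot be improved either. We write $\mathcal H^h$ for the Hausdorff measure with gauge $h$.

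**Theorem 2.** *Let $n\ge2$ and $0<r_0<1$. Let $h:(0,1]\to(0,\infty)$ be nondecreasing, with $h(r)/r^{2n}\to\infty$ as $r\to0$. There are a domain $D$ with $B_{r_0}\subset D\subset B_1\subset\mathbb C^n$ and a psh function $u\in C(\overline D)$ such that*
$$\det(u_{j\bar k})=1\ \text{ in }D,\qquad u=0\ \text{ on }\partial D,\qquad \mathcal H^h(\Sigma(u))>0 .$$
*For $h(r)=r^{2n}\log(e/r)$, the set $\Sigma(u)$ has Hausdorff dimension $2n$.*

Lack of convexity alone does not produce this behaviour. In the real case we remove the convexity hypothesis from Hu's theorem.

**Theorem 3.** *Let $2\le k\le d$, and let $u$ be a continuous $k$-admissible viscosity solution of $\sigma_k(D^2u)=1$ in an open subset of $\mathbb R^d$. Then $\mathcal H^{d-1}(\Sigma(u))=0$.*

For $k\ge3$ the exponent is optimal already among convex solutions [18, 20].

### Method

We use the principle of Savin [22], in the inhomogeneous form developed by Lian and Zhang [19]. Near a nondegenerate quadratic polynomial the equation is locally uniformly elliptic, and uniform closeness to that polynomial implies regularity. Savin's theorem was applied to (1) earlier by Y. Wang [27].

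The principle reduces Theorem 1 to almost everywhere twice differentiability. We prove this without any interior estimate, by showing that the Monge–Ampère measure is carried by the points where $u$ is touched from below by a paraboloid. The argument uses Cheng and Yau's comparison of real and complex Hessian determinants (see [9]).

For Theorem 2, the same principle shows that the non-contact sets of certain obstacle problems detect singular points. We make these sets large by lowering a solution along many thin tubes around algebraic curves. This step was suggested by the discontinuity of the Monge–Ampère operator in $L^1$ [8] and by the "strange term" of Cioranescu and Murat [11].

Theorem 3 has a short, independent proof.

## 2. Tools

Write $Hv=(v_{j\bar k})$. For psh $v$ this is a matrix of measures, and $H_av$ denotes the density of its absolutely continuous part. We normalize the Bedford–Taylor measure so that $\operatorname{MA}(v)=\det Hv\,dV$ for smooth $v$.

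A function is *twice differentiable* at $z_0$ if it equals $q(z)+o(|z-z_0|^2)$ for a real polynomial $q$ of degree at most two. We use Minkowski's inequality, which says that $\det^{1/n}$ is superadditive on nonnegative Hermitian $n\times n$ matrices.

In the following standard facts, $v$ and $w$ are bounded psh functions on a ball $B$.

**(P1)** [1, 2] The operator $\operatorname{MA}$ is continuous under decreasing and under locally uniform convergence. We have $\operatorname{MA}(v+w)\ge \operatorname{MA}(v)+\operatorname{MA}(w)$, and $\operatorname{MA}(\max(v,w))=\operatorname{MA}(v)$ on $\{v>w\}$. If $|v|,|w|\le M$ and $\eta\in C_c^\infty(B)$, integration by parts and the Chern–Levine–Nirenberg inequality give
$$\Big|\int\eta\,\big(\operatorname{MA}(v)-\operatorname{MA}(w)\big)\Big|\le C(\eta,M)\sup|v-w|.$$

**(P2)** (Comparison principle [1].) If $\liminf_{z\to\partial B}(v-w)\ge0$, then
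$$\int_{\{v<w\}}\operatorname{MA}(w)\le\int_{\{v<w\}}\operatorname{MA}(v).$$
If also $\operatorname{MA}(v)\le \operatorname{MA}(w)$, then $v\ge w$.

**(P3)** [9, 6] For $0\le g\in L^\infty(B)$ and $\phi\in C(\partial B)$ there is a unique psh function $S(g,\phi)\in C(\overline B)$ with Monge–Ampère measure $g\,dV$ and boundary values $\phi$. It satisfies
$$\|S(g,\phi)-S(g',\phi')\|_\infty\le\|\phi-\phi'\|_\infty+C\|g-g'\|_{L^2}^{1/n}.$$
It is smooth on $\overline B$ if $\phi$ is smooth and $g$ is smooth and positive on $\overline B$.

**(P4)** We have $\operatorname{MA}(v)\ge\det H_av\,dV$. This follows by mollifying $v$ and using (P1) and Fatou's lemma.

**(P5)** Let $u$ be a continuous solution of (1) with $f$ continuous. Let $\varphi\in C^2$ satisfy $H\varphi(z)>0$. If $u-\varphi$ has a local minimum at $z$, then $\det H\varphi(z)\le f(z)$. At a local maximum the opposite inequality holds. This follows from (P2) on small balls.

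We need the following special case of [19, Theorem 1.7]; see also [15]. Theorem 2 uses only the case $g=0$, which is due to Savin [22].

**Small perturbation theorem.** *Let $F$ be a smooth function of real symmetric matrices, with $F(0)=0$ and $\lambda I\le DF(M)\le\Lambda I$ for $|M|\le2\rho$, where $\lambda,\rho>0$. Let $0<\alpha<1$. There are $\delta,C>0$ with the following property. Suppose $w\in C(\overline B_2)$ is a viscosity solution of $F(D^2w)=g$ with respect to test functions satisfying $|D^2\varphi|\le\rho$. If $\|w\|_\infty\le\delta$ and $\|g\|_{C^\alpha(B_2)}\le\delta$, then $\|w\|_{C^{2,\alpha}(B_{1/2})}\le C$.*

The statement in [19] is pointwise. Applying it at every point of $B_1$ gives this form.

**Lemma 4.** *Let $u,f$ be as in Theorem 1, and let $u$ be twice differentiable at $z_0$. There are $r,\delta_0,c>0$ with the following property. Every continuous solution $v$ of (1) with $|v-u|\le\delta_0$ on $\overline B_{2r}(z_0)$ belongs to $C^{2,\alpha}(B_{r/2}(z_0))$ and satisfies $Hv\ge cI$ there.*

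*Proof.* Let $q$ be the Taylor polynomial of $u$ at $z_0$, and put $A=Hq$. After subtracting the affine part of $q$, the quadratic rescalings of $u$ converge locally uniformly to the quadratic part of $q$. By (P1), $A\ge0$ and $\det A=f(z_0)$. Thus $A>0$.

For a real symmetric matrix $M$, let $M^{1,1}$ be the complex Hessian of $\frac12y^TMy$. If $M\ge0$, then $M^{1,1}\ge0$ and $\operatorname{tr}M^{1,1}=\frac14\operatorname{tr}M$. Hence
$$F(M)=\det(A+M^{1,1})-\det A$$
satisfies the hypotheses above for small $\rho$. By (P5), the function $w(y)=r^{-2}(v-q)(z_0+ry)$ solves
$$F(D^2w)=f(z_0+ry)-f(z_0)$$
in the required sense. The right side has $C^\alpha(B_2)$ norm $O(r^\alpha)$, and $\|w\|_\infty\le o(1)+\delta_0r^{-2}$ as $r\to0$.

Choose $r$ small and then $\delta_0$ small. The small perturbation theorem gives a $C^{2,\alpha}$ bound independent of $v$. The upper bound on $Hv$ and the equation give $Hv\ge cI$. ∎

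## 3. Proof of Theorem 1

By Lemma 4 with $v=u$, and Schauder theory, it suffices to prove the following.

**Proposition 5.** *A continuous psh solution of (1), with $f$ positive and continuous, is twice differentiable almost everywhere.*

*Proof.* Fix a ball $B\Subset\Omega$. For $m\in\mathbb N$, define $\Psi_m$ by letting $\Psi_m+m|z|^2$ be the convex envelope of $u+m|z|^2$ on $\overline B$. Put
$$G_m=\{z\in B:\Psi_m(z)=u(z)\},\qquad G=\bigcup_mG_m .$$

**Step 1: a maximum principle involving only $G$.** Let $\varphi\in C^\infty(\overline B)$ be strictly psh, and put $g=\det H\varphi$. We claim that
$$\max_{\overline B}(\varphi-u)\le\max_{\partial B}(\varphi-u)+C\|f-g\|_{L^2(G)}^{1/n}, \tag{2}$$
where $C$ depends only on $n$ and $B$.

Take a compact neighbourhood $K\subset\Omega$ of $\overline B$, and let
$$u^k(z)=\min_{x\in K}\big(u(x)+k|z-x|^2\big).$$
These functions are semiconcave and converge uniformly to $u$ on $\overline B$. Any choice of minimizers $x_k(z)$ satisfies $x_k(z)\to z$ uniformly on $\overline B$.

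Let $\Gamma_k\subset B$ be the set of points where $u^k-\varphi$ is touched by an affine function lying below it on $\overline B$. The Alexandrov–Bakelman–Pucci inequality for semiconcave functions (see [5, Appendix A]) states that
$$\max_{\overline B}(\varphi-u^k)\le\max_{\partial B}(\varphi-u^k)+C\Big(\int_{\Gamma_k}\det D^2(u^k-\varphi)\,dV\Big)^{1/(2n)}. \tag{3}$$

At almost every $z\in\Gamma_k$, the function $u^k$ is twice differentiable and $D^2(u^k-\varphi)(z)\ge0$. In particular $Hu^k(z)>0$. For large $k$ and small $y$,
$$u(x_k(z)+y)\ge u^k(z+y)-k|z-x_k(z)|^2,$$
with equality at $y=0$. Apply (P5) to the Taylor polynomial of the right side minus $\tau|y|^2$, and let $\tau\to0$. This gives
$$\det Hu^k(z)\le f(x_k(z))\le f(z)+e_k,$$
with constants $e_k\to0$. By Minkowski's inequality, $\det H(u^k-\varphi)\le f-g+e_k$ at $z$.

A nonnegative real symmetric matrix satisfies $\det M\le4^n(\det M^{1,1})^2$. To see this, average $M$ with its conjugate by the complex structure and use Minkowski's inequality. Hence the integrand in (3) is at most $4^n(|f-g|+e_k)^2$.

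Suppose $z\in\Gamma_k$ for infinitely many $k$. Since $z$ is an interior point, the supporting affine functions are bounded. A subsequence converges to an affine function supporting $u-\varphi$ at $z$. As $\varphi+m|z|^2$ is convex for large $m$, it follows that $z\in G$. Thus $\limsup_k1_{\Gamma_k}\le1_G$, and (2) follows from (3) by the reverse Fatou lemma.

**Step 2: $G$ has full measure.** Choose smooth positive functions $g_j$ on $\overline B$ converging to $1_Gf$ in $L^2(B)$. Choose smooth $\phi_j$ converging uniformly to $u$ on $\partial B$. By (P3), the smooth functions $S(g_j,\phi_j)$ converge uniformly to $v=S(1_Gf,u|_{\partial B})$.

Applying (2) to them gives $v\le u$, and (P2) gives $v\ge u$. So $v=u$, and therefore $1_Gf=f$ almost everywhere. Since $f>0$, we get $|B\setminus G|=0$.

**Step 3: the expansion.** We combine Step 2 with Alexandrov's theorem for convex functions and the differentiation theorem for measures. For almost every $z_0\in B$ there is an $m$ such that:

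- $z_0\in G_m$ is a density point of $G_m$;
- $\Psi_m$ is twice differentiable at $z_0$, with Taylor polynomial $q$;
- the positive measure $\Delta u$ satisfies $\Delta u(B_r(z_0))=O(r^{2n})$.

Put $w_r(y)=r^{-2}(u-q)(z_0+ry)$. Since $u\ge\Psi_m$, with equality on $G_m$, we have $w_r\ge-o(1)$ uniformly on $B_3$, and $w_r\to0$ in measure on $B_3$.

By the third property and the mean value formula, the average of $u$ over $B_{3r}(z_0)$ is $u(z_0)+O(r^2)$. So the averages of $w_r$ over $B_3$ are bounded. With the lower bound, this shows that $w_r$ is bounded in $L^1(B_3)$.

Since $\Delta w_r\ge-\Delta q$, we have
$$w_r(y)\le\frac1{|B_s|}\int_{B_s(y)}w_r\,dV+Cs^2. \tag{4}$$
Taking $s=1$ shows that $w_r$ is uniformly bounded on $B_2$. Hence $w_r\to0$ in $L^1(B_2)$. Now (4) gives $\limsup_{r\to0}\sup_{B_1}w_r\le Cs^2$ for every $s\in(0,1)$. Thus $w_r\to0$ uniformly on $B_1$, as required. ∎

## 4. Proof of Theorem 2

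Until the last step we work in $\mathbb C^2$. Let $\mathcal S$ be the class of functions $u\in C(\overline B_2)$ that are psh in $B_2$ and satisfy $\operatorname{MA}(u)=dV$ in $B_1$. It is closed under uniform limits. For $u\in\mathcal S$, we write $\Sigma(u)$ for the singular set in $B_1$.

### 4.1. An obstacle problem that detects singular points

Let $\chi$ be the indicator function of $B_2\setminus\overline B_1$. For $u\in\mathcal S$ and $\varepsilon>0$, put
$$P_\varepsilon u=\sup\{v\text{ psh in }B_2:\ v\le u-\varepsilon\chi\},\qquad O(u,\varepsilon)=\{z\in B_1:P_\varepsilon u(z)<u(z)\}.$$
The obstacle is upper semicontinuous. Hence $P_\varepsilon u$ is psh and $u-\varepsilon\le P_\varepsilon u\le u-\varepsilon\chi$. The non-contact set $O(u,\varepsilon)$ is open.

**Lemma 6.**

(a) *$P_\varepsilon u=u-\varepsilon$ on $\partial B_1$.*

(b) *$\det H_a(P_\varepsilon u)=1$ almost everywhere on $B_1\setminus O(u,\varepsilon)$.*

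(c) *If $u_j\in\mathcal S$ converge uniformly to $u$ and $\varepsilon_j\to0$, then $\bigcap_jO(u_j,\varepsilon_j)\subset\Sigma(u)$.*

*Proof.* Write $P=P_\varepsilon u$.

(a) The complex tangent line at $z\in\partial B_1$ meets $\overline B_1$ only at $z$. Apply the sub-mean inequality to $P$ on small circles in this line.

(b) By Theorem 1, almost every point $z_0$ of the contact set has three properties: it lies outside $\Sigma(u)$, it is a density point of the contact set, and it is a Lebesgue point of the measure $HP$.

At such a point, the functions $w_r(y)=r^{-2}(P-u)(z_0+ry)$ satisfy $w_r\le0$ and $\Delta w_r\ge-C$ on $B_1$, and tend to $0$ in measure. By $L^1_{\rm loc}$ compactness for subharmonic functions, they tend to $0$ in $L^1_{\rm loc}$. On the other hand, $Hw_r\to H_aP(z_0)-Hu(z_0)$ as distributions. So $H_aP(z_0)=Hu(z_0)$.

(c) Let $z_0\in B_1\setminus\Sigma(u)$. By Lemma 4, for large $j$ we have $Hu_j\ge cI$ on a fixed ball $B'\Subset B_1$ about $z_0$. Take $\eta\in C_c^\infty(B')$ with $0\le\eta\le1$ and $\eta(z_0)=1$. For large $j$, the function $u_j-\varepsilon_j(1-\eta)$ is psh, lies below $u_j-\varepsilon_j\chi$, and equals $u_j$ at $z_0$. Hence $z_0\notin O(u_j,\varepsilon_j)$. ∎

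The next two propositions form the inductive step. They allow us to change $u$ by at most $\varepsilon$ so that the new non-contact set, for any prescribed $\varepsilon'>0$, is finely distributed through a given compact part of $O(u,\varepsilon)$.

### 4.2. Solutions whose weak limit has excess mass

**Proposition 7.** *Let $u\in\mathcal S$ and $\varepsilon>0$, and let $Q\subset O(u,\varepsilon)$ be compact. There is a sequence $v_N\in\mathcal S$, with $u-\varepsilon\le v_N\le u$, converging in $L^1(B_2)$ to a psh function $\bar v$ such that*
$$\det H_a\bar v>1\quad\text{almost everywhere on }Q .$$

*Proof.* **Step 1: discs.** Let $\mathbb D$ be the unit disc. For a map $\gamma:\overline{\mathbb D}\to B_2$ holomorphic near $\overline{\mathbb D}$, put
$$J(\gamma)=\frac1{2\pi}\int_0^{2\pi}(u-\varepsilon\chi)(\gamma(e^{i\vartheta}))\,d\vartheta-u(\gamma(0)).$$
By Fatou's lemma, $J$ is upper semicontinuous under uniform convergence.

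Poletsky's theorem [21] concerns an upper semicontinuous function on a domain in $\mathbb C^n$. It says that the largest psh minorant, evaluated at $x$, is the infimum of the boundary averages of the function over such discs centred at $x$. So for each $x\in Q$ there is a disc $\gamma=(\gamma_1,\gamma_2)$ with $\gamma(0)=x$ and $J(\gamma)<0$. By approximation, we may take $\gamma$ to be polynomial with $\gamma_1'(0)\ne0$.

For small $\zeta,a\in\mathbb C$, define
$$\gamma_{\zeta,a}(t)=\gamma\Big(\frac{t+\zeta}{1+\bar\zeta t}\Big)+(0,a),\qquad \Phi(\zeta,a)=\gamma_{\zeta,a}(0)=(\gamma_1(\zeta),\gamma_2(\zeta)+a).$$
There are $\rho\in(0,1)$ and $\delta>0$ such that $\Phi$ maps $\{|\zeta|,|a|<\rho\}$ biholomorphically onto a neighbourhood $V\Subset B_1$ of $x$, and
$$\gamma_{\zeta,a}(\overline{\mathbb D})\subset B_2,\qquad J(\gamma_{\zeta,a})\le-3\delta\qquad\text{for }|\zeta|,|a|<\rho. \tag{5}$$
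Cover $Q$ by finitely many such charts $V$, and take $\delta$ common to all of them.

For each of the corresponding discs, form the product $\prod_{\gamma_1(t)=z_1}(z_2-\gamma_2(t))$, with roots counted by multiplicity. It is a polynomial in $(z_1,z_2)$, is monic in $z_2$, and vanishes on $\gamma(\mathbb C)$. Let $p$ be the product of these polynomials. Let $M\ge1$ bound $|p|$ and $|\partial p/\partial z_2|$ on $\overline B_3$.

**Step 2: the solutions.** Put $\Lambda_N=N^{-1}(\mathbb Z+i\mathbb Z)\cap\mathbb D$ and
$$\psi_N(z)=\frac1{N^2}\sum_{b\in\Lambda_N}\log\frac{|p(z_1,z_2-b)|}{M}.$$
Each summand is psh and nonpositive on $\overline B_2$. We claim that there is $C_0>0$, independent of $N$, such that
$$\frac1{2\pi}\int_0^{2\pi}\psi_N(z_1,z_2+N^{-2}e^{i\vartheta})\,d\vartheta\ge-C_0\qquad\text{for all }z. \tag{6}$$
Indeed, a disc of radius $t$ contains at most $C(1+N^2t^2)$ points of $\Lambda_N$. So for every $w\in\mathbb C$,
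$$\sum_{b\in\Lambda_N}\log\max(|w-b|,N^{-2})\ge-\int_{N^{-2}}^1C(1+N^2t^2)\frac{dt}t\ge-C'N^2 .$$
Factoring the monic polynomial $p(z_1,\cdot)$ gives (6).

Set $c=\delta/C_0$ and
$$\underline v_N=u+\max(c\psi_N,-\varepsilon).$$
This function is continuous and psh, and $\operatorname{MA}(\underline v_N)\ge dV$ in $B_1$. Define $v_N=S(1,\underline v_N|_{\partial B_1})$ on $\overline B_1$, and $v_N=\underline v_N$ on $\overline B_2\setminus B_1$. By (P2),
$$u-\varepsilon\le\underline v_N\le v_N\le u.$$
The middle inequality gives the sub-mean property for $v_N$ at points of $\partial B_1$. Thus $v_N\in\mathcal S$. Pass to a subsequence converging in $L^1(B_2)$ to a psh function $\bar v$.

**Step 3: concentration on thin tubes.** Fix one of the charts $V$, and let $s_N=\exp(-\varepsilon N^2/c)$. Take $N$ large, so that $s_N<N^{-2}$. Let $|\zeta|<\rho$, and let $b\in\Lambda_N$ satisfy $|b|<\rho-N^{-2}$.

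If $|a-b|\le s_N$, then $|p(z_1,z_2-b)|\le Ms_N$ along the disc $\gamma_{\zeta,a}$. So $c\psi_N\le-\varepsilon$ there, and consequently $v_N\le u-\varepsilon\chi$ along this disc. The sub-mean inequality and (5) give
$$v_N(\Phi(\zeta,a))\le u(\Phi(\zeta,a))-3\delta\qquad\text{for }|a-b|\le s_N. \tag{7}$$

Consider the subharmonic function $\varphi(a)=v_N(\Phi(\zeta,a))$. By (7), its mean on $|a-b|=s_N$ is at most $u(\Phi(\zeta,b))-3\delta+o(1)$. By (6) and $v_N\ge u+c\psi_N$, its mean on $|a-b|=N^{-2}$ is at least $u(\Phi(\zeta,b))-\delta-o(1)$. The errors are uniform in $\zeta$ and $b$, because $u$ is uniformly continuous.

For large $N$, Jensen's formula therefore gives
$$\delta\le\frac2\pi\int_{s_N}^{N^{-2}}\varphi_{a\bar a}(\{|a-b|<t\})\frac{dt}t\le\frac{2\varepsilon N^2}{\pi c}\,\varphi_{a\bar a}(\{|a-b|<N^{-2}\}).$$
Each of these small discs thus carries mass at least $\kappa N^{-2}$, where $\kappa=\pi c\delta/(2\varepsilon)$.

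Let $T_N$ be the union, over these $b$, of the disjoint tubes $\Phi(\{|\zeta|<\rho,\ |a-b|<N^{-2}\})$. Then $|T_N|=O(N^{-2})$. The measure $(v_N)_{2\bar2}$ is the integral over $z_1$ of the corresponding measures on the lines $\{z_1=\text{const}\}$. On each line the centres of the tubes form a square grid of mesh $1/N$. Convergence of Riemann sums gives
$$\liminf_{N\to\infty}\int_{T_N}\eta\,(v_N)_{2\bar2}\ge\kappa\int\eta\,dV\qquad\text{for }0\le\eta\in C_c^\infty(V). \tag{8}$$

**Step 4: the limit.** Let $A$ be a constant positive Hermitian matrix with determinant $1$ and least eigenvalue $\lambda(A)$. For $X\ge0$ we have
$$\operatorname{tr}(AX)\ge2\sqrt{\det X},\qquad \operatorname{tr}(AX)\ge\lambda(A)X_{2\bar2}.$$
By Theorem 1, $\det H_av_N=1$ almost everywhere in $B_1$. Hence, as measures on $V$,
$$\operatorname{tr}(A\,Hv_N)\ge2\cdot1_{V\setminus T_N}\,dV+\lambda(A)\,1_{T_N}(v_N)_{2\bar2}.$$
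Letting $N\to\infty$ and using (8), we get $\operatorname{tr}(A\,H\bar v)\ge(2+\kappa\lambda(A))\,dV$ on $V$.

Apply this to a countable dense set of matrices $A$. For almost every $z\in V$, the matrix $X=H_a\bar v(z)$ then satisfies $\operatorname{tr}(AX)\ge2+\kappa\lambda(A)$ for all $A$. Since $\inf_A\operatorname{tr}(AX)=2\sqrt{\det X}$, the matrix $X$ is invertible. Taking $A=\sqrt{\det X}\,X^{-1}$ gives $\det X>1$. ∎

### 4.3. Excess mass forces large non-contact sets

**Proposition 8.** *Let $v_N\in\mathcal S$ be uniformly bounded and converge in $L^1(B_2)$ to a psh function $\bar v$. Let $\varepsilon'>0$, and suppose that $1_{O(v_N,\varepsilon')}\to\nu$ weak-star in $L^\infty(B_1)$. Then $\nu>0$ almost everywhere on $B_1\cap\{\det H_a\bar v>1\}$.*

*Proof.* Let $|v_N|\le M$, so that also $|\bar v|\le M$. Put
$$t=\frac{\varepsilon'}{\varepsilon'+2M},\qquad w_N=(1-t)P_{\varepsilon'}v_N+t\bar v,\qquad K_N=B_1\setminus O(v_N,\varepsilon').$$
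The function $w_N-v_N$ is upper semicontinuous in $B_2$. By Lemma 6(a), it is at most $-(1-t)\varepsilon'+2Mt=0$ on $\partial B_1$. In $B_1$,
$$w_N-v_N\le t(\bar v-v_N),\quad\text{with equality on }K_N. \tag{9}$$

Fix $s\in(0,1)$, and let $Z_N=\{z\in B_1:|\bar v-v_N|\ge s\}$. Then $|Z_N|\to0$. By (P3), the nonpositive functions $\xi_N=S(2\cdot1_{Z_N},0)$ tend uniformly to $0$ on $B_1$.

By (9), the set $U=\{z\in B_1:v_N<w_N+\xi_N-s\}$ lies in $Z_N$. By (P1) and (P2),
$$2|U|\le\int_U\operatorname{MA}(w_N+\xi_N)\le\int_U\operatorname{MA}(v_N)=|U|.$$
So $|U|=0$. An inequality between psh functions that holds almost everywhere holds everywhere. Thus $w_N\le v_N+2s$ in $B_1$ for large $N$.

It follows that $\tilde w_N=\max(w_N,v_N-s)$ satisfies $|\tilde w_N-v_N|\le2s$ in $B_1$. By (9), $w_N>v_N-s$ on $K_N\setminus Z_N$. Put $m=\min(\det H_a\bar v,2)$. Using (P1), (P4), Lemma 6(b) and Minkowski's inequality, we find
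$$\operatorname{MA}(\tilde w_N)\ge1_{K_N\setminus Z_N}\operatorname{MA}(w_N)\ge1_{K_N\setminus Z_N}\,(1-t+t\sqrt m)^2\,dV.$$
For $0\le\eta\in C_c^\infty(B_1)$, the last estimate in (P1) now gives
$$\int_{K_N\setminus Z_N}\eta\,(1-t+t\sqrt m)^2\,dV\le\int\eta\,dV+Cs,$$
with $C$ independent of $N$ and $s$. Let $N\to\infty$ and then $s\to0$. We obtain
$$(1-\nu)(1-t+t\sqrt m)^2\le1\quad\text{almost everywhere}.$$
Hence $\nu>0$ almost everywhere on $\{m>1\}$. ∎

### 4.4. The iteration

Put $\theta(r)=\inf_{0<s\le r}h(s)/s^{2n}$. This function is positive and nonincreasing, tends to $\infty$ as $r\to0$, and satisfies $r^{2n}\theta(r)\le h(r)$. Fix $0<\varepsilon<1/9$ with $1-3\varepsilon>r_0^2$. Set $\varepsilon_j=2^{-j}\varepsilon$ and $u_0=|z|^2$.

**The first non-contact set.** By unitary invariance, $P_\varepsilon u_0=\phi(\log|z|^2)$ for a convex function $\phi$ with $\phi(t)\le e^t$ and $\phi(0)=1-\varepsilon$. Suppose $\phi(\log x)=x$ for some $x\in(0,1)$. Then $\phi$ lies above the tangent line to $e^t$ at $t=\log x$, so
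$$1-\varepsilon\ge x(1-\log x)\ge1-(1-x)^2.$$
Thus $O(u_0,\varepsilon)\supset\{1-\sqrt\varepsilon<|z|^2<1\}$. Choose a closed ball
$$Q_0\subset\{1-\sqrt\varepsilon<|z|^2<1-3\varepsilon\}.$$
Put $g_0=\frac12\theta(1)1_{Q_0}$ and $m_0=\frac12\int g_0\,dV$.

**The induction.** We construct $u_j\in\mathcal S$ with $u_j-\varepsilon_j\le u_{j+1}\le u_j$, and decreasing compact sets $Q_j\subset O(u_j,\varepsilon_j)$. We also construct bounded functions $g_j\ge0$, vanishing off $Q_j$, such that
$$\int g_j\,dV>m_0,\qquad \int_Rg_j\,dV<\ell^4\theta(\ell) \tag{10}$$
for every dyadic cube $R\subset\mathbb R^4$ of side $\ell\le1$. The data for $j=0$ satisfy (10).

Given the data at stage $j$, apply Proposition 7 to $(u_j,\varepsilon_j,Q_j)$. Pass to a subsequence along which $1_{O(v_N,\varepsilon_{j+1})}\to\nu$ weak-star. By Proposition 8, $\nu>0$ almost everywhere on $Q_j$. Choose $\tau>0$ with $\int_{\{\nu\ge\tau\}}g_j\,dV>m_0$, and put
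$$\tilde g_N=\frac{g_j}{\nu}\,1_{\{\nu\ge\tau\}}\,1_{O(v_N,\varepsilon_{j+1})}.$$
These functions are bounded by $L=\|g_j\|_\infty/\tau$, and they converge weak-star to $g_j1_{\{\nu\ge\tau\}}$.

For cubes with $\theta(\ell)>L$, the second inequality in (10) holds for every $\tilde g_N$. Only finitely many other dyadic cubes of side at most $1$ meet $B_1$. By weak convergence, $\tilde g_N$ therefore satisfies all of (10) when $N$ is large.

Fix such an $N$, and set $u_{j+1}=v_N$. Choose a compact set $Q_{j+1}\subset Q_j\cap O(v_N,\varepsilon_{j+1})$ with $\int_{Q_{j+1}}\tilde g_N\,dV>m_0$. Setting $g_{j+1}=\tilde g_N1_{Q_{j+1}}$ completes the induction.

**The limit.** The functions $u_j$ converge uniformly to some $u_\infty\in\mathcal S$ with
$$|z|^2-2\varepsilon\le u_\infty\le|z|^2.$$
By Lemma 6(c), the compact set $E=\bigcap_jQ_j$ lies in $\Sigma(u_\infty)$.

By (10), a subsequence of the measures $g_j\,dV$ converges weakly to a measure $\mu$ on $E$ of mass at least $m_0$. An open ball of radius $r\le1/4$ meets at most $16$ dyadic cubes of the side length $\ell\in[2r,4r)$. Since $\theta$ is nonincreasing,
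$$\mu(B_r(x))\le Cr^4\theta(r). \tag{11}$$

**Conclusion in $\mathbb C^n$.** Write $Z=(z,z')\in\mathbb C^2\times\mathbb C^{n-2}$. For $|z|<1$, put
$$u(Z)=u_\infty(z)+|z'|^2-(1-3\varepsilon).$$
By (P3), $u_\infty$ is a uniform limit of smooth solutions in $B_1$. So $\operatorname{MA}(u)=dV$ by (P1). Moreover,
$$|Z|^2-(1-\varepsilon)\le u\le|Z|^2-(1-3\varepsilon).$$
Let $D$ be the component of $\{u<0\}$ containing $0$. It lies between the balls of radii $\sqrt{1-3\varepsilon}$ and $\sqrt{1-\varepsilon}$, and $u=0$ on $\partial D$.

For a small ball $B'\subset\mathbb C^{n-2}$ about $0$, the set $E\times B'$ lies in $D\cap\Sigma(u)$. (For $n=2$ the factor $B'$ is omitted.) By (11), the product of $\mu$ with Lebesgue measure on $B'$ gives mass at most $Cr^{2n}\theta(r)\le Ch(r)$ to every set of small diameter $r$. The mass distribution principle yields $\mathcal H^h(E\times B')>0$. ∎

## 5. Proof of Theorem 3

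A smooth function $v$ is *admissible* if $\sigma_l(D^2v)>0$ for $1\le l\le k$. We use the comparison principle and the following known facts.

**(R1)** [7] On a ball, the equation $\sigma_k(D^2v)=\text{const}>0$ with smooth boundary data has an admissible solution that is smooth up to the boundary.

**(R2)** [24] On compact subsets, the gradient of such a solution is bounded in terms of the constant and $\|v\|_\infty$.

**(R3)** [10, Theorem 4.1] Let $v,\psi$ be smooth and admissible near the closure of a bounded open set $U$. Suppose that $\sigma_k(D^2v)=1$, that $\psi>v$ in $U$, and that $\psi=v$ on $\partial U$. Then $(\psi-v)^4|D^2v|\le C$ in $U$. The constant depends only on $d$, $k$, and bounds for $\operatorname{diam}U$, $|Dv|$ and $|D\psi|$.

**(R4)** (See [26].) The function $\sigma_k^{1/k}$ is concave on admissible matrices. For admissible $v$ and $l\le k$, the matrix $\sigma_l^{ab}=\partial\sigma_l/\partial M_{ab}$, evaluated at $D^2v$, is positive definite and divergence free. Its trace is $(d-l+1)\sigma_{l-1}$. The least eigenvalue of $(\sigma_k^{ab})$ is at least $c(d,k)\,\sigma_k/\lambda_{\max}(D^2v)$. Since $k\ge2$, we also have $\lambda_{\max}(D^2v)\le\Delta v$.

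The theorem is local, so after rescaling we may assume that $u$ is defined near $\overline B_4$. Take smooth $\phi_j\to u$ uniformly on $\partial B_4$. Let $u_j,v_j$ be the admissible solutions of
$$\sigma_k(D^2u_j)=1,\qquad \sigma_k(D^2v_j)=2^{-k}\quad\text{in }B_4,\qquad u_j=v_j=\phi_j\quad\text{on }\partial B_4 .$$
By comparison, $u_j\to u$ uniformly. Also by comparison, the functions $w_j=v_j-u_j$ are nonnegative and converge uniformly to a continuous function $w$ vanishing on $\partial B_4$.

**Step 1: $u$ is smooth on $\{w>0\}$.** Fix $s>0$. For large $j$, the set $\{w_j>s\}$ lies in the compact subset $\{w\ge s/2\}$ of $B_4$. Apply (R2), and then (R3) with $\psi=v_j-s$. This bounds $D^2u_j$ uniformly on $\{w>3s\}$. The Evans–Krylov theorem and Schauder theory show that $u$ is smooth there.

**Step 2: $\mathcal H^{d-1}(\{w=0\}\cap\overline B_1)=0$.** For a cutoff function $\eta$, (R4) gives
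$$l\int\eta\,\sigma_l(D^2v_j)=\int v_j\,\sigma_l^{ab}(D^2v_j)\,\eta_{ab}.$$
By induction on $l$, it follows that $\int_{B_3}\sigma_l(D^2v_j)\le C$ for $l\le k$, uniformly in $j$.

Let $A_j=(\sigma_k^{ab}(D^2v_j))$. Homogeneity gives $A_j:D^2v_j=k2^{-k}$. Concavity and homogeneity of $\sigma_k^{1/k}$ give $A_j:D^2u_j\ge k2^{1-k}$. Hence
$$\operatorname{div}(A_j\nabla w_j)\le-k2^{-k}.$$

Let $0<s<1/2$ and $L=\log(w_j+s)$. Multiply the last inequality by $\eta^2/(w_j+s)$, where $\eta\in C_c^\infty(B_3)$ equals $1$ on $B_2$. Integration by parts and Young's inequality give
$$k2^{-k}\int\frac{\eta^2}{w_j+s}+\frac12\int\eta^2A_j\nabla L\cdot\nabla L\le2\int A_j\nabla\eta\cdot\nabla\eta\le C.$$
By (R4), $A_j\ge c(\Delta v_j)^{-1}I$. So
$$\int_{B_2}|\nabla L|\le C\Big(\int_{B_2}A_j\nabla L\cdot\nabla L\Big)^{1/2}\Big(\int_{B_2}\Delta v_j\Big)^{1/2}\le C.$$
Also $|L|\le C+(w_j+s)^{-1}$. Thus $\|L\|_{W^{1,1}(B_2)}\le C$, with $C$ independent of $j$ and $s$.

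For fixed $s$ and large $j$, we have $-L>\log(1/(2s))$ near the compact set $K=\{w=0\}\cap\overline B_1$. Multiply $-L/\log(1/(2s))$ by a fixed cutoff in $C_c^\infty(B_2)$ equal to $1$ near $\overline B_1$. The resulting function is at least $1$ near $K$, and its gradient has $L^1$ norm at most $C/\log(1/(2s))$.

Letting $s\to0$ shows that $K$ has zero $1$-capacity. A compact set has zero $1$-capacity exactly when its $\mathcal H^{d-1}$ measure is zero [14, §5.6.3]. Together with Step 1, this proves the theorem. ∎

**Remark.** Step 1 is where the real and complex equations differ. Błocki asked whether solutions with zero boundary values on hyperconvex domains are smooth [12, Question 23], and [25] answered this negatively. Theorem 2 shows that their singular sets can have full dimension, even on domains lying between two arbitrarily close concentric balls.
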